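# Polynomial-Time Estimation of Binary Configuration Probabilities under Unknown and Approximate Sparse Dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study estimation of the joint law of $M$ binary outcomes from $N$ observations when the dependence structure is unknown and only approximately sparse. Sparsity is measured by treewidth. For trees, the Chow–Liu algorithm finds the best-fitting model. For larger treewidth, maximum likelihood is NP-hard, and existing polynomial-time methods lose polynomial factors in $M$. For every fixed $k$, we give a polynomial-time estimator $\hat P$ such that, for every distribution $P$, with high probability,
$$\mathrm{KL}(P\|\hat P)\le O_k(\log M)\inf_{\mathrm{treewidth}(Q)<k}\mathrm{KL}(P\|Q)+O_k\Big(\frac{M\log M\log N}{N}\Big).$$
The remainder is optimal up to logarithms. No positivity, degree or signal-strength condition is needed. The estimate is a generative model with $O_k(M)$ auxiliary variables. A second estimator has efficiently computable configuration probabilities and, under correct specification, the same rate up to one logarithm. Both extend to covariates through arbitrary first-stage regressions.

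## 1. Introduction

A shopping basket, a record of advertising exposures and a combination of treatments are all vectors in $\{0,1\}^M$. Their law has $2^M-1$ free parameters, so estimating it requires structure. The analyst seldom knows which items interact, and interactions assumed to be absent are usually just weak.

Belloni, Chen and Harding (2024) seek an estimator that adapts to an unknown independence structure, has an optimal rate, and can be computed. They assume that only $s$ generalized correlation coefficients in the representation of Bahadur (1961) are nonzero, and estimate them at the rate $\sqrt{sM/N}+\sqrt{M\log M/N}$. Two obstacles remain when $M$ is large. The optimization has $2^M-M-1$ variables. Also, $s$ grows multiplicatively over independent groups, so it is exponential even when the items form independent pairs.

We pursue the same goal with sparsity measured by treewidth. This covers independent groups, Markov chains, and structures with hubs. Chow and Liu (1968) showed how to find the best tree model, but finding the best model of treewidth two is NP-hard (Srebro 2003). We ask whether a polynomial-time estimator can nevertheless compete with the best model of bounded treewidth, using about as few observations as an analyst who knows the structure.

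Our estimator removes items in rounds. Each round finds many small groups, each nearly independent of the remaining items given a still smaller conditioning set. Such procedures can stall, because removing the wrong items destroys the sparsity of those that remain. We therefore let conditioning sets contain items that were removed earlier. These return as auxiliary copies. Every round can then be compared with the same benchmark model, and errors add across rounds instead of multiplying.

**Contributions.** First, we prove an oracle inequality in Kullback–Leibler divergence, with a logarithmic approximation factor and a nearly optimal remainder, for a polynomial-time estimator (Theorem 1). To our knowledge, neither feature was previously available for general unknown structures of treewidth two or more. Second, we give an estimator with efficiently computable joint, marginal and conditional probabilities that is nearly rate-optimal under correct specification (Theorem 2). Third, with covariates, we reduce the problem to regressions involving a bounded number of items (Theorem 3). We apply this to policy evaluation with many binary treatments.

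**Related Literature.** For unknown trees, Daskalakis and Pan (2021) and Bhattacharyya et al. (2023) obtain nearly linear sample sizes in polynomial time. Choo et al. (2024) and Bhattacharyya et al. (2024) do so for polytrees and chordal Bayesian networks, given the undirected skeleton.

For unknown structures of bounded treewidth, Karger and Srebro (2001) recover a constant fraction of the best likelihood gain over independence. That guarantee allows a divergence of order $M$ even under correct specification. Narasimhan and Bilmes (2004) and Chechetka and Guestrin (2007) bound the divergence, but lose polynomial factors in $M$ in both the sample size and the tolerated misspecification. Methods for factor graphs and Markov random fields (Abbeel et al. 2006, Klivans and Meka 2017) need conditional probabilities bounded away from zero.

Several of our tools are borrowed. The grouping of items by local tests comes from Chechetka and Guestrin (2007), and fast rates for such tests appear in Bhattacharyya et al. (2023). Removing pieces with small boundary is the idea behind protrusion methods in graph algorithms (Fomin et al. 2012). Our rounding step follows Bar-Yehuda et al. (2006), and our second estimator follows the separator recursion of Robertson and Seymour (1995). The new ingredients are the reuse of removed items and Lemma 4, which charges the misspecification only once for a whole round.

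## 2. Problem Formulation

We observe $N$ independent copies of $(X,Y)$, where $Y\in\{0,1\}^V$, $V=\{1,\dots,M\}$ and $M\ge2$. The covariate $X$ takes values in an arbitrary space, and is constant in the *no-covariate case*. The target is $P(y\mid x)=\mathbb P(Y=y\mid X=x)$. The loss of a conditional law $Q$ is
$$\mathrm{KL}(P\|Q)=\mathbb E\log\frac{P(Y\mid X)}{Q(Y\mid X)},$$
with the expectation over a fresh observation.

A *tree decomposition* is a tree $T$ with a *bag* $B_t\subseteq V$ at each node, such that the nodes whose bags contain any given item form a nonempty subtree. Let $\mathcal Q_k$ be the set of conditional laws
$$Q(y\mid x)=\prod_{t\in T}\psi_t(y_{B_t},x),\qquad\psi_t\ge0,$$
over all tree decompositions with bags of at most $k$ items. These are the models of treewidth less than $k$. The decomposition does not depend on $x$. The *misspecification* is
$$\Delta_k=\inf_{Q\in\mathcal Q_k}\mathrm{KL}(P\|Q).$$

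Let $G$ be the graph joining items that share a bag. We use two standard facts.

- **(F1)** If $W$ separates $A$ from $A'$ in $G$, then $Y_A$ and $Y_{A'}$ are independent under $Q$ given $(Y_W,X)$ (Lauritzen 1996, Proposition 3.8).
- **(F2)** For every $R\subseteq V$, there is a bag $B$ such that each component of $G-B$ contains at most half of $R$ (Robertson and Seymour 1986).

### 2.1. Connection to Other Models

**Example 1 (Independent groups).** If the items form independent groups of size at most $k$, then $\Delta_k=0$. The Bahadur expansion is the product of the groups' expansions. If group $g$ has $s_g$ nonzero coefficients, the whole law has $\prod_g(1+s_g)-1$. For $M/2$ dependent pairs this is $2^{M/2}-1$, while $k=2$.

**Example 2 (Chains and networks).** A Markov chain in an unknown order has $\Delta_2=0$. Letting $r$ anchor products enter every factor raises $k$ by at most $r$. A Bayesian network with in-degree at most $r$ and a chordal skeleton has $\Delta_k=0$ for $k=(r+1)^2$. To see this, take a clique tree of the skeleton and add to each bag the parents of its members.

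**Example 3 (Weak extra interactions).** Suppose $P(y)\propto Q(y)\exp(\sum_S\theta_S\prod_{j\in S}y_j)$ with $Q\in\mathcal Q_k$. Then $\Delta_k\le\sum_S|\theta_S|$, whatever the number and order of the extra terms.

The class $\mathcal Q_k$ does not contain every sparse Bahadur model. A single coefficient of high order already encodes the noisy parity problem, for which no polynomial-time algorithm is known.

**Notation.** We write $P_A$ and $P_{A|W}$ for marginal and conditional laws, always given $X$. Divergences between conditional laws are averaged under $P$. The conditional Shannon entropy of $Y_A$ given $(Y_W,X)$ is $h(A\mid W)$, and
$$I(A;A'\mid W)=h(A\mid W)+h(A'\mid W)-h(A\cup A'\mid W).$$
For probability vectors, $H^2(p,q)=\sum(\sqrt p-\sqrt q)^2$. Logarithms are natural. The symbols $\lesssim$ and $\asymp$ hide absolute constants, and $C_k=2^{O(k^3)}$ may change from line to line. Arithmetic operations have unit cost.

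## 3. Technical Assumptions

Fix $k\ge1$ and $\delta\in(0,1)$, and put
$$d=39k^3,\qquad D=d+2k.$$
The estimators use only the laws of sets of at most $D$ items. Equivalently, they use only marginal probabilities and generalized correlation coefficients of order at most $D$.

**Assumption 1 (First stage).** From half of the sample we have estimates $\hat p_U(\cdot\mid x)$ for all $|U|\le D$. For a known $\varepsilon\in(0,1]$, with probability at least $1-\delta$,
$$\max_{|U|\le D}\mathbb E_X\,H^2\big(P_U(\cdot\mid X),\hat p_U(\cdot\mid X)\big)\le\varepsilon.$$

The estimates for different sets need not be mutually consistent.

**Remark 1.** Without covariates, this assumption holds for every $P$. Chernoff's bound gives $\mathbb P(|\sqrt{\hat p}-\sqrt p|\ge t)\le2e^{-nt^2}$ for a frequency $\hat p$ based on $n$ observations. There are at most $(4M)^D$ cells in total. Empirical frequencies therefore satisfy Assumption 1 with $\varepsilon=C_k\log(M/\delta)/N$, once $N$ is large enough that this is at most one.

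For disjoint $A,A',W$ with at most $D$ items in total, compute the conditional mutual information under $\hat p_{A\cup A'\cup W}(\cdot\mid x)$. Let $\hat I(A;A'\mid W)$ be its average over the covariates in the other half of the sample. For $U=A\cup W$, let the kernel $\hat K_{A|W}$ be the conditional law of $Y_A$ given $Y_W$ under
$$\tilde p_U=(1-\varepsilon)\hat p_U+\varepsilon2^{-|U|}.$$
Finally, set
$$\eta=\varepsilon\log(6/\varepsilon)+\frac{\log(M/\delta)}{N}.$$

**Lemma 1.** *Under Assumption 1, there are an absolute constant $c\ge1$ and $\nu=C_k\eta$ such that, with probability at least $1-2\delta$, for all sets as above,*
$$\hat I\le cI+\nu,\qquad I\le c\hat I+\nu,\qquad\mathrm{KL}(P_{A|W}\|\hat K_{A|W})\le\nu.\tag{1}$$

## 4. Proposed Estimators

Fix $W\subseteq V$ with $|W|\le2k$ and a threshold $\tau\ge0$. A set $U\subseteq V\setminus W$ with $2\le|U|\le d$ is *linked* if $\hat I(U';U\setminus U'\mid W)>\tau$ for every nonempty proper subset $U'$. The *$(W,\tau)$-blocks* are the classes of the finest partition of $V\setminus W$ that splits no linked set. Blocks are always computed on all of $V\setminus W$, including items already removed.

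Thresholds range over the finite set consisting of zero and all values of $\hat I$. At the largest threshold, all blocks are singletons.

**The elimination estimator $\hat P$.** We define a law $\hat P_R$ on $\{0,1\}^R$ recursively and return $\hat P=\hat P_V$. If $|R|<28k$, let $\hat P_R=\tilde p_R$. Otherwise perform one round.

1. *Candidates.* Consider pairs $(A,W)$ with $W\subseteq V$, $|W|\le2k$, $A\subseteq R\setminus W$ and $2k<|A|\le7k$. Let $C$ be the union of the $(W,\tau)$-blocks that meet $A$. The triple $(A,W,C)$ is a candidate if $C\cap R=A$.

2. *Threshold.* Choose the smallest $\tau$ at which there are weights $z_i\ge0$ on the candidates with
$$\sum_iz_i\ge\frac{|R|}{56k},\qquad\sum_{i:\,v\in C_i}z_i\le1\quad\text{for all }v\in V.\tag{2}$$
This is a linear feasibility problem.

3. *Selection.* Candidates $i$ and $j$ *conflict* if $A_i\cup W_i$ meets $C_j$ or $A_j\cup W_j$ meets $C_i$. Each candidate conflicts with itself. Repeatedly select the remaining candidate whose remaining conflicts have the least total weight, and delete those conflicts. Number the selected candidates $1,\dots,m$.

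4. *Recursion.* Put
$$R'=\Big(R\setminus\bigcup_{i\le m}A_i\Big)\cup\bigcup_{i\le m}W_i.\tag{3}$$
Let $\hat P_R$ be the marginal on $R$ of $\hat P_{R'}\prod_{i\le m}\hat K_{A_i|W_i}$.

Step 2 always succeeds: at the largest threshold, take disjoint sets $A$ of size $2k+1$ with $W=\emptyset$. To sample from $\hat P_R$, draw $Y_{R'}$, draw each $Y_{A_i}$ from its kernel, and discard the coordinates in $R'\setminus R$. The discarded coordinates are the auxiliary copies.

**The separator estimator $\tilde P$.** For disjoint $R,F\subseteq V$ with $|F|\le4k$, we define $\tilde P_{R|F}$ recursively and return $\tilde P=\tilde P_{V|\emptyset}$. If $|R|=1$, use $\hat K_{R|F}$. Otherwise choose the smallest $\tau$ for which some $S\subseteq V$ with $|S|\le2k$ satisfies
$$|C\cap R|\le|R|/2\quad\text{and}\quad|C\cap F|\le2k\qquad\text{for every $(S,\tau)$-block }C.$$
With $R_C=R\cap C$ and $F_C=S\cup(F\cap C)$, set
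$$\tilde P_{R|F}=\sum_{y_{S\setminus(R\cup F)}}\hat K_{S\setminus F|F}\prod_{C:\,R_C\ne\emptyset}\tilde P_{R_C|F_C}.\tag{4}$$

Both procedures return valid probability distributions, and neither needs to know $\Delta_k$.

## 5. Theoretical Results

### 5.1. Rates of Convergence without Covariates

Here the first stage uses empirical frequencies, and $N\ge C_k\log(M/\delta)$.

**Theorem 1 (Elimination estimator).** *For every distribution $P$ on $\{0,1\}^M$, with probability at least $1-2\delta$,*
$$\mathrm{KL}(P\|\hat P)\lesssim k^{13}(\log M)\,\Delta_k+C_k\frac{M\log(M/\delta)\log N}{N}.$$
*The estimator is computed in time $NM^{O(k^3)}$, and one draw from it takes time $C_kM$.*

Even for independent items, the minimax risk is at least of order $M/N$. The remainder is therefore optimal up to logarithms for fixed $k$. If $\Delta_k=0$, Pinsker's inequality shows that $\tilde O_k(M/\alpha^2)$ observations suffice to estimate the probabilities of all events simultaneously within $\alpha$.

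**Theorem 2 (Separator estimator).** *For every distribution $P$ on $\{0,1\}^M$, with probability at least $1-2\delta$,*
$$\mathrm{KL}(P\|\tilde P)\le C_kM\log M\Big(\Delta_k+\frac{\log(M/\delta)\log N}{N}\Big).$$
*The estimator is computed in time $NM^{O(k^3)}$. For every $J\subseteq V$ and $y_J$, the probability $\tilde P(Y_J=y_J)$ can be evaluated exactly in time $C_kM\log M$.*

By Example 2, correctly specified polytrees and chordal networks of bounded in-degree can thus be estimated in polynomial time from nearly linear samples, without knowing the skeleton.

**Table 1.** Polynomial-time estimators for fixed $k$. The approximation factor refers to the large-sample limit.

| Estimator | Structure | Approximation factor | Sample size in $M$ if correctly specified |
|---|---|---|---|
| Chow–Liu | unknown tree | $1$ | nearly linear |
| Bhattacharyya et al. (2024) | known chordal skeleton | $1$ | nearly linear |
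| Narasimhan–Bilmes; Chechetka–Guestrin | unknown, bounded treewidth | polynomial in $M$ | higher polynomial |
| Theorem 1 | unknown, bounded treewidth | $O(\log M)$ | nearly linear |
| Theorem 2 | unknown, bounded treewidth | $O(M\log M)$ | nearly linear |

### 5.2. Rates of Convergence with Covariates

**Theorem 3.** *Under Assumption 1, with probability at least $1-2\delta$,*
$$\mathrm{KL}(P\|\hat P)\lesssim k^{13}(\log M)\,\Delta_k+C_kM\eta,\qquad\mathrm{KL}(P\|\tilde P)\le C_kM(\log M)(\Delta_k+\eta).$$
*The time bounds of Theorems 1 and 2 hold after fitting the first stage, counting each evaluation of $\hat p_U$ as one operation.*

Any first-stage method can be used, including local-linear smoothing and sparse regression on high-dimensional covariates. Up to logarithms, the estimation error for the full law is $M$ times the error for a bounded number of items. By Remark 1, Theorems 1 and 2 are special cases.

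### 5.3. Analysis of One Round

Fix any $Q\in\mathcal Q_k$ with $\Delta=\mathrm{KL}(P\|Q)<\infty$. For $C\subseteq V\setminus W$, define
$$\mathrm{dep}(C\mid W)=\max_{U\subseteq V\setminus W,\ |U|\le d}I(U\cap C;\,U\setminus C\mid W).$$
This is the strongest dependence across the boundary of $C$ that a small set reveals. The first lemma relates it to the blocks.

**Lemma 2.** *Suppose (1) holds and $|W|\le2k$.*

*(a) If $c\,\mathrm{dep}(C\mid W)+\nu\le\tau$, then $C$ is a union of $(W,\tau)$-blocks.*

*(b) If $C$ is a union of $(W,\tau)$-blocks, then $\mathrm{dep}(C\mid W)\le d(c\tau+\nu)$.*

The next lemma shows that a round can proceed at a small threshold, whatever happened earlier.

**Lemma 3.** *For every $R\subseteq V$ with $|R|\ge28k$, there are at least $|R|/(56k)$ pairwise disjoint sets $C_i$, with sets $W_i\subseteq V\setminus C_i$, such that*
$$|W_i|\le2k,\qquad2k<|C_i\cap R|\le7k,\qquad\mathrm{dep}(C_i\mid W_i)\le\frac{56kd\,\Delta}{|R|}.$$

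The algorithm may select other sets, unrelated to the decomposition of $Q$. The main lemma bounds the cost of any such selection.

**Lemma 4.** *Let $R\subseteq V$, and let $C_i,W_i\subseteq V$ for $i\le m$. Suppose that, for all $i$ and $j$,*
$$|W_i|\le2k,\qquad C_i\cap W_j=\emptyset,\qquad\mathrm{dep}(C_i\mid W_i)\le\gamma.$$
*Suppose also that the sets $A_i=C_i\cap R$ are pairwise disjoint. With $R'$ as in (3),*
$$h(R')+\sum_ih(A_i\mid W_i)-h(R\cup R')\le\Delta+2kd\gamma\,|R\cup R'|.\tag{5}$$

Two features of (5) matter. The term $\Delta$ appears once, however many sets are removed. The other term scales with the current number of items rather than with $M$, which cancels the factor $1/|R|$ in Lemma 3.

## 6. Application: Multiple Binary Treatments

Let $Y$ record $M$ binary treatments, so that $P$ is the generalized propensity score. Let $O\in[0,1]$ be an outcome and $\mu(y,x)=\mathbb E[O\mid Y=y,X=x]$. Consider a known policy $g$ with $g(y\mid x)\le\Lambda P(y\mid x)$. Under unconfoundedness, its value is $\theta=\mathbb E\sum_yg(y\mid X)\mu(y,X)$.

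Take $\tilde P$ and a regression estimate $\hat\mu$ with values in $[0,1]$, and put $\hat w=\min\{g/\tilde P,\Lambda\}$. On $n$ further observations, draw $Y_i'\sim g(\cdot\mid X_i)$ and form the doubly robust estimate (Robins et al. 1994)
$$\hat\theta=\frac1n\sum_{i=1}^n\Big[\hat\mu(Y_i',X_i)+\hat w(Y_i,X_i)\{O_i-\hat\mu(Y_i,X_i)\}\Big].$$

**Corollary 1.** *Conditionally on the training data, on the event of Theorem 3,*
$$\mathbb E(\hat\theta-\theta)^2\le4\Lambda^2\Big[\frac1n+C_kM(\log M)(\Delta_k+\eta)\,\mathbb E\{(\hat\mu-\mu)(Y,X)\}^2\Big].$$

For bounded $\Lambda$, the dependence on the number of treatments is nearly linear. For a policy that assigns one fixed combination, $\Lambda$ is typically exponential in $M$.

## 7. Discussion

For fixed treewidth, an unknown and misspecified dependence structure costs only logarithmic factors in risk and polynomial time. Three limitations remain.

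First, both estimators are improper, meaning that they need not lie in $\mathcal Q_k$. The elimination estimator can be sampled, but we do not know how to evaluate its individual configuration probabilities efficiently. The separator estimator can be evaluated, but tolerates less misspecification. We leave open whether one estimator can have both properties.

Second, we do not know whether the factor $\log M$ can be made constant.

Third, the exponent $O(k^3)$ makes the procedures theoretical as stated. Some growth with $k$ is expected, since $\mathcal Q_k$ contains noisy parities of $k$ unknown items.

## Appendix

**Proof of Lemma 1.** Let $\phi(u,v)=u\log(u/v)-u+v$, with $\phi(0,0)=0$. For $v>0$,
$$\phi(u,v)\asymp(\sqrt u-\sqrt v)^2\log(e+u/v).\tag{6}$$
Indeed, the ratio of the two sides is a positive continuous function of $u/v$, with positive finite limits at $0$, $1$ and $\infty$. Let $\ell(s)=s\log(6/s)$. On $[0,2]$ this function is increasing, concave and at least $s$.

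Take two laws $p,p'$ of a triple $(a,b,w)$ with $H^2(p,p')=s>0$. For one cell, put $u=p(a,b,w)$ and $v=p(a,w)p(b,w)/p(w)$, with $v=0$ if $p(w)=0$. Define $u',v'$ likewise. Then $v\ge u^2$, and the conditional mutual information $I(p)$ is the sum of $\phi(u,v)$ over cells.

The square root of any event's probability differs by at most $\sqrt s$ between $p$ and $p'$. The map $(r_1,r_2,r_3)\mapsto r_1r_2/r_3$ has partial derivatives bounded by one in absolute value on the convex set $0\le r_1,r_2\le r_3$. Hence $|\sqrt v-\sqrt{v'}|\le3\sqrt s$, and
$$(\sqrt{u'}-\sqrt{v'})^2\le2(\sqrt u-\sqrt v)^2+32s.\tag{7}$$
We claim that $\phi(u',v')\lesssim\phi(u,v)+\ell(s)$.

- If $u'\le v'$, this follows from (6) and (7).
- If $v'<u'<4s$, then (6) gives $\phi(u',v')\lesssim u'\log(e+1/u')\lesssim\ell(s)$.
- If $u'\ge4s$, each of the four probabilities defining $u'/v'$ is within a constant factor of its value under $p$. Thus $\log(e+u'/v')\lesssim\log(e+u/v)$. Also $\log(e+u'/v')\le\log(e+1/u')\le\log(6/s)$. Apply these two bounds to the two terms in (7).

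Summing over cells gives $I(p')\lesssim I(p)+2^D\ell(s)$, and the same holds with $p,p'$ exchanged. Apply this at each $x$ and integrate, using the concavity of $\ell$.

The quantities averaged in $\hat I$ lie in $[0,D]$, and there are at most $(4M)^D$ triples. By Bernstein's inequality, with probability $1-\delta$, each average and its expectation are within a factor two of each other, up to an additive $C_k\log(M/\delta)/N$. This proves the first two bounds in (1).

Finally, $H^2(\hat p_U,\tilde p_U)\le2\varepsilon$, so $\mathbb E_XH^2(P_U,\tilde p_U)\le6\varepsilon$. Since $\tilde p_U\ge\varepsilon2^{-D}$, (6) gives $\mathrm{KL}(P_U\|\tilde p_U)\le C_k\ell(\varepsilon)$. By the chain rule, the same bound holds for the kernels. ∎

**Proof of Lemma 2.** (a) Every $U\subseteq V\setminus W$ with $|U|\le d$ has $\hat I(U\cap C;U\setminus C\mid W)\le\tau$. So $C$ splits no linked set.

(b) Take such a $U$. Split it repeatedly along bipartitions with $\hat I\le\tau$, until every part $U_l$ is linked or a singleton. There are fewer than $d$ splits, so
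$$\sum_lh(U_l\mid W)-h(U\mid W)\le d(c\tau+\nu).$$
Each part lies inside or outside $C$. By subadditivity, the left side is at least $I(U\cap C;U\setminus C\mid W)$. ∎

**Proof of Lemma 3.** Root the decomposition of $Q$. By duplicating bags, assume every node has at most two children. Assign each item of $R$ to the highest node whose bag contains it.

Working upward, cut off the remaining subtree at a node as soon as it carries more than $3k$ assigned items. This divides $T$ into $n$ connected parts. Each carries at most $7k$ items, and each part other than the root part carries more than $3k$. Thus $n\ge|R|/(7k)\ge4$.

The parts form a rooted tree, in which at least half have at most one child. Keep those parts, excluding the root part. Their number $m_0$ is at least $n/2-1\ge|R|/(28k)$.

For a kept part, let $C_i$ be the items that appear only in its bags. Let $W_i$ be the items that appear both in its bags and elsewhere. At most two tree edges leave the part, so $|W_i|\le2k$. An item assigned to the part but outside $C_i$ lies in the top bag of its child part. There are at most $k$ such items, so $2k<|C_i\cap R|\le7k$.

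The $C_i$ are disjoint, and all $W_i$ lie in $V_0=V\setminus\bigcup_iC_i$. By (F1), $Q=Q_{V_0}\prod_iQ_{C_i|W_i}$. For any ordering $\prec$ of the indices, the chain rule gives
$$\Delta\ge h(V_0)+\sum_ih(C_i\mid W_i)-h(V)=\sum_iI\Big(C_i;\,(V_0\setminus W_i)\cup\bigcup_{j\prec i}C_j\,\Big|\,W_i\Big).$$
Let $U_i$ attain $\mathrm{dep}(C_i\mid W_i)$. If this value is positive, $U_i$ meets at most $d-1$ other sets $C_j$. In a uniformly random ordering, all of them precede $i$ with probability at least $1/d$. In that event the $i$th term is at least $\mathrm{dep}(C_i\mid W_i)$.

Averaging gives $\sum_i\mathrm{dep}(C_i\mid W_i)\le d\Delta$. Hence at least half of the indices have $\mathrm{dep}(C_i\mid W_i)\le2d\Delta/m_0\le56kd\Delta/|R|$. ∎

To prove Lemma 4, we need an ordering of items that suits both $Q$ and the selected sets. For a map $\omega$ from items to sets, write $\omega(A)=\bigcup_{v\in A}\omega(v)$.

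**Lemma 5.** *Let $\mathcal W\subseteq R^*\subseteq V$. Suppose each $v\in V$ has a set $\omega(v)\subseteq\mathcal W$ of size at most $2k$, which is empty when $v\in\mathcal W$. Then there is an ordered set $Z$ with $R^*\subseteq Z\subseteq V$ and $|Z|\le2k|R^*|$, such that for every $v\in Z$:*

*(i) all items of $\omega(v)$ precede $v$;*

*(ii) a set $\pi(v)$ of fewer than $13k^2$ predecessors separates $v$ in $G$ from its other predecessors.*

*Proof.* Root $T$, and fix a node $t(v)$ whose bag contains $v$. Call a node set $\mathcal F$ *closed* if it is closed under lowest common ancestors. In that case each component of $T-\mathcal F$ is adjacent to at most two nodes of $\mathcal F$, one above and one below.

Let $B(\mathcal F)$ be the union of the bags of $\mathcal F$, and let $\Omega(\mathcal F)=\omega(B(\mathcal F))$. Place one *mark* at $t(u)$ for each $u\in\Omega(\mathcal F)$. There are at most $2k^2|\mathcal F|$ marks.

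Start from the closure $\mathcal F_n$ of $\{t(v):v\in R^*\}$, which has $n\le2|R^*|$ nodes. We delete nodes one at a time and maintain the following invariant:

> $\mathcal F$ is closed, and every component of $T-\mathcal F$ carries at most $8k^2$ marks.

Initially all marks are on $\mathcal F_n$, so the invariant holds. Given a nonempty $\mathcal F$, form a tree on it by joining each node to its nearest proper ancestor in $\mathcal F$. At least half of its nodes have at most one child. Deleting any such node $t$ leaves a closed set.

Let $K_t$ be the component of $T-(\mathcal F\setminus\{t\})$ containing $t$. Every node of $T$ lies in at most two of the sets $K_t$. By averaging, some deletable $t$ has at most $8k^2$ marks in $K_t$. Delete it. The other components are unchanged and no new marks appear, so the invariant persists.

We obtain $\emptyset=\mathcal F_0\subset\dots\subset\mathcal F_n$. Let $Z=B(\mathcal F_n)$, which contains $R^*$ and has at most $2k|R^*|$ items. Order it in stages $j=1,\dots,n$. At stage $j$, list the unlisted items of $\Omega(\mathcal F_j)$, and then those of $B(\mathcal F_j)$. A stage lists at most $2k^2+k$ items. An item $v$ with $\omega(v)\ne\emptyset$ is outside $\mathcal W$, so it is listed as a bag item, after $\omega(v)$. This proves (i).

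Suppose $v$ is listed at stage $j$. All its bags lie in one component $K$ of $T-\mathcal F_{j-1}$. Let $\pi(v)$ be its predecessors that appear in a bag of $K$. These are of three kinds:

- items of the at most two bags adjacent to $K$;
- items of $\Omega(\mathcal F_{j-1})$ whose marks lie in $K$;
- other items of stage $j$.

Hence $|\pi(v)|<2k+8k^2+2k^2+k\le13k^2$. A path in $G$ from $v$ to an item that appears in no bag of $K$ must pass through an item appearing both inside and outside $K$. That item belongs to an adjacent bag, and so to $\pi(v)$. This proves (ii). ∎

**Proof of Lemma 4.** Let $\iota(v)$ be the least $i$ with $v\in C_i$, and put $\omega(v)=W_{\iota(v)}$. If there is no such $i$, put $\iota(v)=\infty$ and $\omega(v)=\emptyset$. Every item of $\mathcal W=\bigcup_iW_i$ has $\iota=\infty$.

Apply Lemma 5 with $R^*=R\cup R'$, and let $Z_i=\{v\in Z:\iota(v)=i\}$. Then $A_i\subseteq Z_i$ and $R'\subseteq Z_\infty$. By (F1), $Q_Z=\prod_{v\in Z}Q_{v|\pi(v)}$. Since $\mathrm{KL}(P_Z\|Q_Z)\le\Delta$,
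$$\sum_{v\in Z}h(v\mid\pi(v))\le h(Z)+\Delta.\tag{8}$$

Fix $v\in Z$ and put
$$U=\{v\}\cup\pi(v)\cup\omega(\{v\}\cup\pi(v)).$$
Then $|U|\le13k^2(1+2k)\le d$, and all items of $U\setminus\{v\}$ precede $v$. Write $U_i$, $U_{\ge i}$ and $U_{>i}$ for the parts of $U$ on which $\iota=i$, $\iota\ge i$ and $\iota>i$.

For finite $i$ with $U_i\ne\emptyset$, we have $W_i\subseteq U_{>i}$ and $U_{\ge i}\cap C_i=U_i$. Therefore
$$I(U_i;\,U_{>i}\setminus W_i\mid W_i)\le\gamma.\tag{9}$$
If also $i<\iota(v)$, then $W_i=\omega(u)$ for some $u\in\pi(v)$. So $W_i$ precedes $v$, and $v\in U_{>i}\setminus W_i$. By (9) and the chain rule,
$$h(v\mid U_{>i}\setminus\{v\})\le h(v\mid U_{\ge i}\setminus\{v\})+\gamma.$$
If instead $i=\iota(v)<\infty$, (9) gives
$$h(v\mid W_i\cup(U_i\setminus\{v\}))\le h(v\mid U_{\ge i}\setminus\{v\})+\gamma.$$
Start from $h(v\mid U\setminus\{v\})\le h(v\mid\pi(v))$ and apply these inequalities in increasing order of $i$. There are at most $d$ steps. Further conditioning only lowers entropy, so
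$$h\big(v\mid\omega(v)\cup\{\text{predecessors of }v\text{ in }Z_{\iota(v)}\}\big)\le h(v\mid\pi(v))+d\gamma.$$
Sum over $v$ and use (8):
$$h(Z_\infty)+\sum_{i\le m}h(Z_i\mid W_i)-h(Z)\le\Delta+d\gamma|Z|.$$
The left side is the divergence of $P_Z$ from $P_{Z_\infty}\prod_iP_{Z_i|W_i}$. The marginal of the latter law on $R\cup R'$ is $P_{R'}\prod_iP_{A_i|W_i}$. Marginalization does not increase divergence, and $|Z|\le2k|R\cup R'|$. This proves (5). ∎

**Proof of Theorem 3.** Work on the event (1), with $Q$ and $\Delta$ as in Section 5.3. The estimators do not depend on $Q$, so we may take the infimum over $Q$ at the end.

*Progress of a round.* Write $i\sim j$ for conflict. Since $|A_i\cup W_i|\le9k$, (2) implies that within any subfamily of candidates,
$$\sum_iz_i\sum_{j\sim i}z_j\le2\sum_iz_i\sum_{v\in A_i\cup W_i}\ \sum_{j:\,v\in C_j}z_j\le18k\sum_iz_i.$$
Each selection therefore deletes weight at most $18k$. It follows that $m\ge\beta|R|$, where $\beta=1/(1008k^2)$.

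The selected sets $A_i$ are disjoint and $|A_i|>|W_i|$, so $|R'|\le(1-\beta)|R|$. There are thus at most $\beta^{-1}\log M$ rounds, and the sizes $|R|$ sum to at most $M/\beta$. This gives the sampling time. There are $M^{O(k^3)}$ tests and thresholds, and each linear program has size $M^{O(k)}$. This gives the fitting time.

*Threshold of a round.* Put $\tau^*=56ckd\Delta/|R|+\nu$. By Lemma 2(a), each set $C_i$ of Lemma 3 is a union of $(W_i,\tau^*)$-blocks. Hence $(C_i\cap R,W_i)$ defines a candidate whose third set lies within $C_i$. Unit weights on these candidates satisfy (2). Rounding $\tau^*$ down to the threshold grid changes no block, so the chosen threshold is at most $\tau^*$.

*Loss of a round.* By Lemma 2(b) and the absence of conflicts, the selected candidates satisfy the conditions of Lemma 4 with $\gamma=d(c\tau^*+\nu)$. By monotonicity of divergence under marginalization,
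$$\begin{aligned}\mathrm{KL}(P_R\|\hat P_R)&\le\mathrm{KL}\Big(P_{R\cup R'}\,\Big\|\,\hat P_{R'}\prod_i\hat K_{A_i|W_i}\Big)\\&=\Big[h(R')+\sum_ih(A_i\mid W_i)-h(R\cup R')\Big]\\&\qquad+\mathrm{KL}(P_{R'}\|\hat P_{R'})+\sum_i\mathrm{KL}(P_{A_i|W_i}\|\hat K_{A_i|W_i}).\end{aligned}$$
Using (1), (5) and $|R\cup R'|\le2|R|$, we get
$$\mathrm{KL}(P_R\|\hat P_R)\le\mathrm{KL}(P_{R'}\|\hat P_{R'})+(1+224c^2k^2d^3)\Delta+C_k|R|\nu.$$
The final table contributes at most $\nu$. Summing over rounds, with $d=39k^3$, proves the bound for $\hat P$.

*The separator estimator.* Consider a call $(R,F)$ with $|R|\ge2$. By (F2), there is a union $S^*$ of two bags such that each component $K$ of $G-S^*$ contains at most half of $R$ and at most half of $F$. By (F1),
$$\mathrm{dep}(K\mid S^*)\le I(K;V\setminus(K\cup S^*)\mid S^*)\le\Delta.$$
Lemma 2(a) shows that the blocks at threshold $c\Delta+\nu$ refine these components. The chosen threshold $\tau$ is therefore at most $c\Delta+\nu$.

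Let $S$ be the chosen set. Apply Lemma 4 to $R\cup F$, with the $(S,\tau)$-blocks as the $C_i$ and every $W_i=S$. Together with Lemma 2(b), this gives
$$\sum_Ch(C\cap(R\cup F)\mid S)-h((R\cup F)\setminus S\mid S)\le C_k|R|(\Delta+\nu).$$
Subtracting the nonnegative quantity $\sum_Ch(C\cap F\mid S)-h(F\setminus S\mid S)$ from the left side yields
$$\sum_Ch(R_C\mid F_C)-h(R\setminus S\mid F\cup S)\le C_k|R|(\Delta+\nu).$$
Decomposing the divergence as before, now with (4), gives
$$\mathrm{KL}(P_{R|F}\|\tilde P_{R|F})\le C_k|R|(\Delta+\nu)+\sum_{C:\,R_C\ne\emptyset}\mathrm{KL}(P_{R_C|F_C}\|\tilde P_{R_C|F_C}).$$
A call with $|R|=1$ costs at most $\nu$. The sets $R$ at each depth are disjoint, and there are at most $1+\log_2M$ depths. Summing proves the bound for $\tilde P$.

There are $O(M\log M)$ calls, which gives the fitting time. To evaluate $\tilde P(Y_J=y_J\mid x)$, tabulate at each call the probability of the event's restriction to $R$, for each of the at most $2^{4k}$ values of $y_F$. Equation (4) computes this table from those of the child calls. ∎

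**Proof of Corollary 1.** Each summand of $\hat\theta$ is bounded in absolute value by $1+\Lambda\le2\Lambda$, so the variance is at most $4\Lambda^2/n$. With $w=g/P$, the bias is $\mathbb E[(\hat w-w)(\mu-\hat\mu)]$.

Put $\bar P=\max\{\tilde P,g/\Lambda\}$, so that $\hat w=g/\bar P$. Since $P\ge g/\Lambda$, we have $|\sqrt{\bar P}-\sqrt P|\le|\sqrt{\tilde P}-\sqrt P|$. Hence, wherever $P>0$,
$$|\hat w-w|=(\sqrt{\hat w}+\sqrt w)\sqrt{\hat w}\,\frac{|\sqrt{\bar P}-\sqrt P|}{\sqrt P}\le2\Lambda\frac{|\sqrt{\tilde P}-\sqrt P|}{\sqrt P}.$$
Thus $\mathbb E(\hat w-w)^2\le4\Lambda^2\,\mathbb E_XH^2(P,\tilde P)\le4\Lambda^2\,\mathrm{KL}(P\|\tilde P)$. Apply the Cauchy–Schwarz inequality and Theorem 3. ∎
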